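\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\hypersetup{hidelinks}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\cH{\mathcal{H}}
\def\cQ{\mathcal{Q}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Critical exponents for one-dimensional parabolic equations]{One-dimensional parabolic equations with measurable coefficients: a short proof of the Dong--Li theorem and the sharp range of exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For $0<\kappa<1$ write $p_\pm=2/(1\mp\kappa)$. Dong and Li proved that there is a coefficient $\kappa\le a\le\kappa^{-1}$, smooth off a compact null set, such that $u_t=au_{xx}$ has a solution with $u_{xx}$ in weak $L_{p_+}$ but not in $L_{p_+}$, and such that the $W^{1,2}_{p_+}$ estimate fails. We give a short proof of the full theorem. The solution is a single series, and one summation by parts shows that $u_t$ and $u_{xx}$ both lie between $\kappa M$ and $M$, where $M$ is a sum of cutoff functions. By a separate elementary argument, we prove unique solvability in $W^{1,2}_p$ for all $p_-<p<p_+$, so the exponents of Dong and Li are optimal. It follows that the Alexandrov maximum principle holds exactly for $p>\max\{3/2,p_-\}$.
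\end{abstract}

\maketitle

\section{Introduction}

Let $a=a(t,x)$ be a measurable function of two real variables with
\begin{equation}\label{eq:ell}
 \kappa\le a\le\kappa^{-1},\qquad 0<\kappa<1.
\end{equation}
This paper concerns the equations
\begin{equation}\label{eq:nondiv}
 u_t-au_{xx}=f
\end{equation}
and
\begin{equation}\label{eq:div}
 v_t-(av_x)_x=f_x,
\end{equation}
which are linked by $v=u_x$, and the corresponding estimates
\begin{equation}\label{eq:est}
 \|u_t\|_{L_p}+\|u_{xx}\|_{L_p}\le N\|f\|_{L_p},
 \qquad
 \|v_x\|_{L_p}\le N\|f\|_{L_p}.
\end{equation}

Krylov \cite{Krylov2016} showed that \eqref{eq:nondiv} is solvable in $W^{1,2}_p$ for $p$ near $2$, and found counterexamples for $p<3/2$ and $p>3$. Dong and Li \cite{DL} recently proved that \eqref{eq:est} holds for $|p-2|<c\kappa$ and can fail at
\[
 p_+=\frac2{1-\kappa}\qquad\text{and}\qquad p_-=\frac2{1+\kappa}.
\]
See also \cite{SS} for a reduction of the problem to two-valued coefficients. The main theorem of \cite{DL}, restated as Theorem \ref{thm:main} below, is the counterexample at $p_+$. Its proof follows the convex integration method of M\"uller and \v Sver\'ak \cite{MS}, with the staircase laminates of Faraco \cite{Faraco} and of Astala, Faraco, and Sz\'ekelyhidi \cite{AFS}. A local replacement lemma splits the value of $(u_t,u_{xx})$ on a rectangle by an oscillation in $x$. It then splits one of the new values, on each of many smaller rectangles, by a finer oscillation in $t$. The lemma is iterated, and convergence is derived from the identity $\int w_tw_{xx}=0$.

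Our main purpose is to give a simpler proof of this theorem. We write the solution as one series,
\[
 u=m\Big(t+\frac{x^2}2\Big)
 +\sum_{n\ge m}\chi_n(t,x)\Big(\frac{b_n'(\lambda_nt)}{\lambda_n}+\frac{b_n(\lambda_nx)}{\lambda_n^2}\Big),
\]
where $b_n$ is periodic and $\chi_n$ is a fixed cutoff function multiplied by periodic functions of one variable. We do not follow the values of the pair $(u_t,u_{xx})$. Instead we compare both derivatives with the single function $M=\text{const}+\sum\chi_n$. A summation by parts gives
\begin{equation}\label{eq:intro-key}
 \kappa M\le u_t\le M,\qquad \kappa M\le u_{xx}\le M,
\end{equation}
and likewise for the partial sums. This bound does three things. It shows that $a=u_t/u_{xx}$ satisfies \eqref{eq:ell}, it gives convergence in $W^{1,2}_2$ by domination, and it reduces both level set estimates to those for $M$. Since the whole square $[\kappa M,M]^2$ is admissible, the two variables can oscillate in the same step, with the same profile and frequency. Since the summation by parts is valid for all values of the cutoffs in $[0,1]$, transition layers need no attention. Thus the proof has no successive splittings, no replacement lemma, no subdivision into rectangles, and no energy identity.

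From \cite{DL} we keep the initial polynomial, the idea of raising the derivatives by one at step $n$ while giving up a proportion $1/((1-\kappa)n)$ in each variable, the two-valued profile which does this, and the use of the approximants as test functions. Products of rapidly oscillating periodic functions were used earlier by Kazaniecki and Wojciechowski \cite{KW} to disprove $L_1$ inequalities between derivatives.

We also replace the interpolation argument behind the positive result of \cite{DL} by an elementary one, which gives the whole interval $p_-<p<p_+$. The optimal endpoints were left open in \cite{DL}. We apply the area formula to the parabolic normal map of Krylov \cite{Krylov1976} and Tso \cite{Tso}, and integrate with respect to the opening of the paraboloid. This idea comes from the elliptic theory. Truncated Hessian determinants were studied by \v Sver\'ak \cite{Sverak}, and integration over scales appears in Baernstein and Montgomery-Smith \cite{BM}. Sharp Hessian inequalities were recently obtained by such integrations by Guerra \cite{Guerra} and by Chen, Trudinger, and Wang \cite[Section 3]{CTW}. As an application we find the optimal exponent in the Alexandrov maximum principle in one space dimension. For the elliptic problem see \cite{AIM,CTW}.

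The results are stated in Section \ref{sec:main}, and solvability is proved in Section \ref{sec:positive}. Section \ref{sec:construction} contains the whole proof of the main theorem and uses nothing from Section \ref{sec:positive}. Sections \ref{sec:dual} and \ref{sec:alex} treat the exponent $p_-$ and the maximum principle.

\section{Main results}\label{sec:main}

We use the domains
\[
 \cQ=(0,1)\times\bR,\qquad Q=(-1,0)\times(-1,1),
\]
and write $\partial_pQ$ for the union of the bottom and the lateral sides of $Q$. The space $W^{1,2}_p$ consists of the functions with $u,u_x,u_{xx},u_t\in L_p$, and $\mathring W^{1,2}_p$ is its subspace of functions vanishing at the initial time. The space $\cH^1_p$ consists of the functions with $v,v_x\in L_p$ and $v_t\in L_p(W^{-1}_p)$. A weak solution of \eqref{eq:div} with zero initial data is a function $v\in\cH^1_p$ with $\int v\varphi_t=\int(av_x+f)\varphi_x$ for all smooth $\varphi$ that are compactly supported in $x$ and vanish at the final time. We write $L_{p,\infty}$ for weak $L_p$.

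The first theorem extends \cite[Theorem 2.1]{DL} to the optimal range.

\begin{theorem}\label{thm:positive}
Assume \eqref{eq:ell} and let $p_-<p<p_+$. For each $f\in L_p(\cQ)$, equation \eqref{eq:nondiv} has exactly one solution $u\in\mathring W^{1,2}_p(\cQ)$, and \eqref{eq:div} has exactly one weak solution $v\in\cH^1_p(\cQ)$ with zero initial data. They satisfy
\[
 \|u\|_{W^{1,2}_p}+\|v\|_{\cH^1_p}\le N(\kappa,p)\|f\|_{L_p}.
\]
The same is true in $Q$ with zero data on $\partial_pQ$.
\end{theorem}

The main theorem is \cite[Theorem 2.2]{DL}, together with the smoothness assertion that follows it there. Let $D\subset\subset(-1/4,0)\times(-1/2,1/2)$ be any nonempty open rectangle.

\begin{theorem}[Dong--Li]\label{thm:main}
Let $0<\kappa<1$ and $p=p_+$. There are a Borel function $a:Q\to[\kappa,\kappa^{-1}]$ and constants $c,N>0$ with the following properties.

(i) The equation $u_t=au_{xx}$ holds a.e.\ in $Q$ for some $u\in W^{1,2}_2(Q)$ such that $u$ and $u_x$ are bounded and continuous and, for all large $\tau$,
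\begin{equation}\label{eq:tail}
 c\tau^{-p}\le|\{(t,x)\in D:u_{xx}(t,x)>\tau\}|\le N\tau^{-p}.
\end{equation}
Both $u_t$ and $u_{xx}$ belong to $L_{p,\infty}(D)\setminus L_p(D)$. The functions $a$ and $u$ are smooth off a compact null set $\Sigma\subset D$.

(ii) There is a sequence $\phi_j\in C_0^\infty(Q)$ with
\begin{equation}\label{eq:upper}
 \|\phi_j\|_{L_\infty}+\|\phi_{j,x}\|_{L_\infty}+\|\phi_{j,t}-a\phi_{j,xx}\|_{L_p(Q)}\le N
\end{equation}
and
\begin{equation}\label{eq:lower}
 \int_D|\phi_{j,xx}|^p\,dx\,dt\ge c\log j.
\end{equation}
\end{theorem}

As in \cite{DL}, differentiation in $x$ gives the result in divergence form.

\begin{corollary}\label{cor:div}
In the setting of Theorem \ref{thm:main}, $v=u_x$ is a bounded continuous weak solution of $v_t=(av_x)_x$ in $Q$ with $v_x\in L_{p,\infty}(D)\setminus L_p(D)$. The functions $v_j=\phi_{j,x}$ are uniformly bounded and solve \eqref{eq:div} with data $f_j$ bounded in $L_p(Q)$, while $\int_D|v_{j,x}|^p\ge c\log j$.
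\end{corollary}

The duality argument of \cite{DL} carries the counterexample over to $p_-$.

\begin{theorem}\label{thm:dual}
Let $\widetilde a(t,x)=a(-1-t,x)$, with $a$ from Theorem \ref{thm:main}. There are $f_j\in C_0^\infty(Q)$ with $\|f_j\|_{L_{p_-}(Q)}=1$ such that any solutions $z_j\in W^{1,2}_2(Q)$ of $z_{j,t}-\widetilde az_{j,xx}=f_j$ satisfy
\[
 \|z_j\|_{L_1(Q)}\to\infty,\qquad \|z_{j,xx}\|_{L_1(Q)}\to\infty.
\]
\end{theorem}

No boundary condition is imposed here. Hence the theorem applies to the $W^{1,2}_2$ solutions of Theorem \ref{thm:positive} in $Q$. It also applies to those in $\cQ$, after shifting time and extending $\widetilde a$ by $1$ and $f_j$ by $0$. Taking $u=z_j$ and $v=z_{j,x}$, we see that both estimates in \eqref{eq:est} fail at $p_-$.

\begin{theorem}\label{thm:alex}
Let $0<\kappa<1$ and $1<p<\infty$. There is a constant $N=N(\kappa,p)$ such that
\begin{equation}\label{eq:alex}
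 \sup_Qu\le\sup_{\partial_pQ}u_++N\|(u_t-au_{xx})_+\|_{L_p(Q)}
\end{equation}
for all $a$ satisfying \eqref{eq:ell} and all $u\in W^{1,2}_p(Q)\cap C(\overline Q)$ if and only if $p>\max\{3/2,p_-\}$.
\end{theorem}

\section{The positive estimates between \texorpdfstring{$p_-$ and $p_+$}{the critical exponents}}\label{sec:positive}

\begin{lemma}\label{lem:apriori}
Let $a$ satisfy \eqref{eq:ell} on $\bR^2$ and let $2\le p<p_+$. For all $\phi\in C_0^\infty(\bR^2)$,
\begin{equation}\label{eq:apriori}
 \|\phi_t\|_{L_p}+\|\phi_{xx}\|_{L_p}\le N(\kappa,p)\|\phi_t-a\phi_{xx}\|_{L_p}.
\end{equation}
\end{lemma}

\begin{proof}
Put $A=\max\{\phi_t,\phi_{xx}\}$ and $B=\min\{\phi_t,\phi_{xx}\}$, and let $R$ be a rectangle containing $\supp\phi$. For $\tau>0$ set
\[
 h=\tau(t+x^2/2)-\phi,\qquad \Phi=(h_x,\,h-xh_x).
\]
Then $|\det D\Phi|=|h_th_{xx}|$ and $h_th_{xx}=(\tau-A)(\tau-B)$.

Given $(\xi,\eta)\in\bR^2$, the nonempty closed set $\{h\le\xi x+\eta\}$ has bounded intersection with every half-plane $\{t\ge T\}$. It therefore has a point with the largest value of $t$. At that point $\Phi=(\xi,\eta)$, $h_{xx}\ge0$, and $h_t\ge0$. Thus $\Phi$ maps $\{A\le\tau\}$ onto $\bR^2$. Outside $R$, the map $\Phi$ agrees with the bijection $\Phi_0=\tau(x,t-x^2/2)$. Hence $\Phi_0(R)\subset\Phi(R\cap\{A\le\tau\})$, and the area formula gives
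\[
 \tau^2|R|\le\int_{R\cap\{A\le\tau\}}h_th_{xx}.
\]
On the other hand, $\int_Rh_th_{xx}=\tau^2|R|$, because $\phi_t$, $\phi_{xx}$, and $\phi_t\phi_{xx}$ have integral zero. Subtracting, we obtain
\[
 \int_{\{A>\tau\}}(\tau-A)(\tau-B)\,dx\,dt\le0.
\]

Let $p>2$. We multiply by $\tau^{p-3}$ and integrate over $\tau>0$. For $A>0$,
\[
 \int_0^A\tau^{p-3}(\tau-A)(\tau-B)\,d\tau
 =\frac{A^{p-1}}{(p-1)(p-2)}\Big(B-\frac{p-2}pA\Big),
\]
so Fubini's theorem gives
\[
 \int A_+^{p-1}\Big(B-\frac{p-2}pA\Big)\le0.
\]
With $f=\phi_t-a\phi_{xx}$, condition \eqref{eq:ell} implies $B\ge\kappa A-\kappa^{-1}|f|$ wherever $A>0$. Therefore
\[
 \Big(\frac2p-\frac2{p_+}\Big)\int A_+^p\le\frac1\kappa\int A_+^{p-1}|f|,
\]
and $\|A_+\|_{L_p}\le N\|f\|_{L_p}$ by H\"older's inequality. Together with the same bound for $-\phi$, this proves \eqref{eq:apriori}. The constant stays bounded as $p\downarrow2$, which gives the case $p=2$.
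\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
Let $\Omega$ be $\bR$ or the circle $\bR/4\bZ$. We use the classical fact that, for $1<p<\infty$ and $0<T<\infty$, the heat operator is an isomorphism from $\mathring W^{1,2}_p((0,T)\times\Omega)$ onto $L_p((0,T)\times\Omega)$; see \cite[Chapter IV]{LSU}. By the method of continuity, unique solvability of \eqref{eq:nondiv} in $(0,1)\times\Omega$ follows once the first estimate in \eqref{eq:est} is known for all $u\in\mathring W^{1,2}_p$ and all $a$ satisfying \eqref{eq:ell}. Here the lower order terms are controlled by $\|u\|_{L_p}\le\|u_t\|_{L_p}$ and interpolation.

Suppose first that $2\le p<p_+$, and fix $\zeta\in C_0^\infty(\bR)$ with $\zeta=1$ on $[-1,1]$. Estimate \eqref{eq:apriori} extends to $\phi\in W^{1,2}_p(\bR\times\Omega)$. On the line this follows by density. On the circle, apply it to $\zeta(x/L)\phi$, divide by $L^{1/p}$, and let $L\to\infty$. Now let $u\in\mathring W^{1,2}_p((0,1)\times\Omega)$. Extend $u$ by zero for $t<0$ and as a solution of the heat equation for $t>1$, and extend $a$ by $1$. Then $\sup_t\|u(t,\cdot)\|_{L_p(\Omega)}<\infty$. We apply \eqref{eq:apriori} to $\zeta(t/L)u$. The extra term $L^{-1}\zeta'(t/L)u$ has $L_p$ norm $O(L^{-1+1/p})$, so letting $L\to\infty$ gives the required estimate.

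If $p_-<p<2$, then $2<p'<p_+$. Let $u\in\mathring W^{1,2}_p$, and let $w\in W^{1,2}_{p'}$ vanish at $t=1$. For smooth functions $\int(u_tw_{xx}+u_{xx}w_t)=-\int(u_xw_x)_t=0$. By density we get the identity used in \cite[Section 5]{DL},
\begin{equation}\label{eq:duality}
 \int(u_t-au_{xx})\,w_{xx}=-\int u_{xx}\,(w_t+aw_{xx}).
\end{equation}
By the previous case with time reversed, every $g\in L_{p'}$ equals $w_t+aw_{xx}$ for some such $w$ with $\|w_{xx}\|_{L_{p'}}\le N\|g\|_{L_{p'}}$. Hence $\|u_{xx}\|_{L_p}\le N\|u_t-au_{xx}\|_{L_p}$, and the bound for $u_t$ follows.

The function $v=u_x$ solves \eqref{eq:div} and satisfies the stated estimate. If $v$ is a weak solution with $f=0$, put $u=\int_0^tav_x\,ds$. The weak formulation says that $u_x=v$. Thus $u\in\mathring W^{1,2}_p$ and $u_t=au_{xx}$, so $u=0$ and $v=0$.

Finally, the problems in $Q$ reduce to those on the circle by a time shift and reflection across $x=\pm1$. We extend $a$ evenly and the solution oddly. We extend $f$ oddly for \eqref{eq:nondiv} and evenly for \eqref{eq:div}. For such data the periodic solution is odd by uniqueness, and so it vanishes at $x=\pm1$.
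\end{proof}

\section{The series and its critical integrability}\label{sec:construction}

In this section $p=p_+$, so that $1-\kappa=2/p$. The constants $c,N>0$ do not depend on $n$, $j$, or $\tau$.

\subsection{The series}

Fix an integer $m\ge p$. For $n\ge m$ let
\[
 \mu_n=1-\frac1{(1-\kappa)n}=1-\frac p{2n}\in[1/2,1).
\]
Mollifying the indicator function of $[0,\mu_n]+\bZ$, we obtain a smooth $1$-periodic function $\psi_n:\bR\to[0,1]$ with mean $\mu_n$ and
\begin{equation}\label{eq:psi}
 |\{\psi_n=1\}\cap[0,1]|>\mu_n-n^{-2},\qquad
 |\supp\psi_n\cap[0,1]|<\mu_n+n^{-2}.
\end{equation}
There is a smooth $1$-periodic function $b_n$ with
\begin{equation}\label{eq:b}
 b_n''=1-(1-\kappa)n(1-\psi_n),
\end{equation}
because the right-hand side has mean zero.

Take $\chi_m\in C_0^\infty(D)$ with $0\le\chi_m\le1$ and $\chi_m=1$ on some disc. For $n\ge m$ define
\[
 \chi_{n+1}=\chi_n\,\psi_n(\lambda_nt)\,\psi_n(\lambda_nx),
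 \qquad
 w_n=\chi_n\Big(\frac{b_n'(\lambda_nt)}{\lambda_n}+\frac{b_n(\lambda_nx)}{\lambda_n^2}\Big).
\]
The compact sets $E_n=\{\chi_n=1\}$ and $K_n=\supp\chi_n$ decrease with $n$, and $E_n\subset K_n\subset D$. We choose $\lambda_m,\lambda_{m+1},\dots$ in turn, each so large that
\begin{equation}\label{eq:error}
 |w_n|+|w_{n,x}|+|w_{n,t}-\chi_nb_n''(\lambda_nt)|+|w_{n,xx}-\chi_nb_n''(\lambda_nx)|\le2^{-n}
\end{equation}
on $\bR^2$, and
\begin{equation}\label{eq:recursion}
 |E_{n+1}|\ge(\mu_n-n^{-2})^2|E_n|,\qquad |K_{n+1}|\le(\mu_n+n^{-2})^2|K_n|.
\end{equation}
This is possible because $\chi_n$ and $b_n$ do not depend on $\lambda_n$. Indeed, the left-hand side of \eqref{eq:error} is $O(1/\lambda_n)$ uniformly, by the product rule. For \eqref{eq:recursion}, recall that if $I\subset\bR$ is a measurable $1$-periodic set and $F\subset\bR^2$ has finite measure, then
\[
 |\{(t,x)\in F:\lambda t\in I,\ \lambda x\in I\}|\to|I\cap[0,1]|^2\,|F|
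 \quad\text{as }\lambda\to\infty.
\]
(This is clear for rectangles and follows for general $F$ by approximation.) We apply it to $(F,I)=(E_n,\{\psi_n=1\})$ and $(F,I)=(K_n,\supp\psi_n)$, and use \eqref{eq:psi}.

Since $(\mu_n\pm n^{-2})^2=\exp(-p/n+O(n^{-2}))$, it follows from \eqref{eq:recursion} that
\begin{equation}\label{eq:size}
 cn^{-p}\le|E_n|\le|K_n|\le Nn^{-p}.
\end{equation}

For $j\ge m$ set
\[
 u_j=m\Big(t+\frac{x^2}2\Big)+\sum_{n=m}^{j-1}w_n,
 \qquad
 M_j=m+\frac1p+\sum_{n=m}^{j-1}\chi_n.
\]

\begin{lemma}\label{lem:key}
At every point, $u_{j,t}$ and $u_{j,xx}$ belong to the interval $[\kappa M_j,M_j]$.
\end{lemma}

\begin{proof}
Let $y$ stand for either $t$ or $x$. Since $\chi_{n+1}\le\chi_n\psi_n(\lambda_ny)\le\chi_n$, formula \eqref{eq:b} gives
\begin{equation}\label{eq:step}
 \chi_n-(1-\kappa)n(\chi_n-\chi_{n+1})\le\chi_nb_n''(\lambda_ny)\le\chi_n.
\end{equation}
Write $S=m+\sum_{n=m}^{j-1}\chi_n=M_j-1/p$. Summation by parts yields
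\[
 \sum_{n=m}^{j-1}n(\chi_n-\chi_{n+1})
 =(m-1)\chi_m+\sum_{n=m}^{j-1}\chi_n-(j-1)\chi_j\le S-1.
\]
The errors in \eqref{eq:error} add up to at most $2^{1-m}\le1/m\le1/p$. Summing \eqref{eq:step}, we find that $u_{j,t}$ and $u_{j,xx}$ are at most $S+1/p=M_j$ and at least
\[
 S-(1-\kappa)(S-1)-\frac1p=\kappa S+\frac1p\ge\kappa M_j.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} (i)}

The functions $M_j$ increase to a limit $M\le\infty$. On $E_n$ we have $\chi_m=\dots=\chi_n=1$, and off $K_n$ we have $\chi_k=0$ for all $k\ge n$. Hence
\[
 E_n\subset\{M>n+1\}\subset K_n.
\]
Thus, for $\tau\ge m+1$, the set $\{M>\tau\}$ lies in $D$, and by \eqref{eq:size}
\begin{equation}\label{eq:Mtail}
 c\tau^{-p}\le|\{M>\tau\}|\le N\tau^{-p}.
\end{equation}
In particular $M\in L_{p,\infty}(D)\setminus L_p(D)$, and $M\in L_2(Q)$ because $p>2$.

By \eqref{eq:error}, $u_j$ and $u_{j,x}$ converge uniformly to continuous functions $u$ and $u_x$, which are bounded in $Q$. Moreover, $u=u_j$ off $K_j$. So $u$ is smooth off the compact null set $\Sigma=\bigcap_jK_j\subset D$, and the derivatives of $u_j$ converge there to those of $u$. By Lemma \ref{lem:key} and dominated convergence, $u_{j,t}$ and $u_{j,xx}$ converge in $L_2(Q)$. Therefore $u\in W^{1,2}_2(Q)$, and
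\begin{equation}\label{eq:key}
 \kappa M\le u_t\le M,\qquad\kappa M\le u_{xx}\le M\qquad\text{off }\Sigma.
\end{equation}

Define $a=u_t/u_{xx}$ off $\Sigma$ and $a=1$ on $\Sigma$. Then $a$ is Borel, it is smooth off $\Sigma$, and $u_t=au_{xx}$ there. By \eqref{eq:key}, $\kappa\le a\le\kappa^{-1}$. Finally, \eqref{eq:Mtail} and \eqref{eq:key} give \eqref{eq:tail} and $u_t,u_{xx}\in L_{p,\infty}(D)\setminus L_p(D)$. \qed

\subsection{Proof of Theorem \ref{thm:main} (ii)}

Fix $\zeta\in C_0^\infty(Q)$ with $\zeta=1$ on $D$, and put $\phi_j=\zeta u_j$ for $j\ge m$. (For $j<m$ take $\phi_j=\phi_m$.) The function $u_{j,t}-au_{j,xx}$ vanishes off $K_j$, where $u_j=u$. By Lemma \ref{lem:key}, its absolute value is at most $\kappa^{-1}M_j\le\kappa^{-1}(j+1)$. Since $u_j$ and $u_{j,x}$ are bounded in $Q$ uniformly in $j$,
\[
 |\phi_j|+|\phi_{j,x}|\le N,\qquad
 |\phi_{j,t}-a\phi_{j,xx}|\le N+Nj\mathbf 1_{K_j}.
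\]
Now \eqref{eq:upper} follows from $|K_j|\le Nj^{-p}$. For $m\le n\le j$ we have $M_j\ge n$ on $E_n$. Hence, by Lemma \ref{lem:key} and \eqref{eq:size},
\[
 \int_D|\phi_{j,xx}|^p\ge\kappa^p\int_DM_j^p
 \ge\kappa^p\sum_{n=m}^j\big(n^p-(n-1)^p\big)|E_n|
 \ge c\sum_{n=m}^j\frac1n,
\]
which gives \eqref{eq:lower}. \qed

\section{Failure at the lower exponent}\label{sec:dual}

\begin{proof}[Proof of Theorem \ref{thm:dual}]
We follow \cite[Section 6]{DL}. With $u$ and $\zeta$ as in Section \ref{sec:construction}, let
\[
 w(t,x)=(\zeta u)(-1-t,x),\qquad g=w_t+\widetilde aw_{xx}.
\]
The function $(\zeta u)_t-a(\zeta u)_{xx}$ vanishes a.e.\ in $D$ and is smooth off $\Sigma$, so $g\in C_0^\infty(Q)$. Since $w_{xx}\in L_2(Q)\setminus L_{p_+}(Q)$ and $p_-=p_+'$, there are $f_j\in C_0^\infty(Q)$ with $\|f_j\|_{L_{p_-}}=1$ and $\int f_jw_{xx}\to\infty$. As $w$ has compact support in $Q$, the integration by parts in \eqref{eq:duality} needs no boundary condition on $z_j$. It gives
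\[
 \int_Qf_jw_{xx}=-\int_Qz_{j,xx}\,g=-\int_Qz_j\,g_{xx}.
\]
Both $g$ and $g_{xx}$ are bounded, and the theorem follows.
\end{proof}

\section{The Alexandrov maximum principle}\label{sec:alex}

We use two classical facts. First, $W^{1,2}_p(Q)$ embeds continuously in $C(\overline Q)$ for $p>3/2$; see \cite[Chapter II]{LSU}. Second, if $a$ satisfies \eqref{eq:ell}, $w\in W^{1,2}_2(Q)$, and $w_t-aw_{xx}\le0$ a.e., then $\sup_Qw\le\sup_{\partial_pQ}w_+$; see \cite{Krylov1976,Tso}.

\begin{proof}[Proof of Theorem \ref{thm:alex}]
Let $p>\max\{3/2,p_-\}$. By H\"older's inequality we may assume $p\le2$. By density and the embedding we may assume that $u$ is smooth in $\overline Q$. Then $f=(u_t-au_{xx})_+$ is bounded. Let $z\in W^{1,2}_2(Q)\subset W^{1,2}_p(Q)$ solve $z_t-az_{xx}=f$ with $z=0$ on $\partial_pQ$. Theorem \ref{thm:positive} and the embedding give $\sup_Q|z|\le N\|f\|_{L_p}$. The second fact, applied to $u-z$, now proves \eqref{eq:alex}.

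If $p\le p_-$, take the functions $z_j$ of Theorem \ref{thm:dual} with zero data on $\partial_pQ$. Inequality \eqref{eq:alex} for $\widetilde a$ and $\pm z_j$ would make them uniformly bounded, which is impossible. If $p\le3/2$, take $a=1$. Then \eqref{eq:alex} would imply by duality that the Green function of the heat operator in $Q$, with an interior pole, belongs to $L_3(Q)$. This is false, because it differs from the heat kernel $G$ by a bounded function and $\int G(s,x)^3\,dx=c/s$.
\end{proof}

\end{document}
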